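\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathtt{C}}
\newcommand{\D}{\mathtt{D}}
\newcommand{\E}{\mathtt{E}}
\newcommand{\PP}{\mathtt{P}}
\newcommand{\pf}{\mathsf{f}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\rH}{\widetilde H}
\newcommand{\hdim}{\dim_{\mathrm h}}
\newcommand{\vcdim}{\dim_{\mathrm{VC}}}
\newcommand{\ndim}{\dim_{\mathrm N}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sd}{sd}
\newcommand{\aside}[1]{\begin{center}\emph{#1}\end{center}}

\title{Holes That No Completion Can Fill}
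\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yang proved that the homological dimension of a class of boolean functions is at least its VC dimension, and asked whether the gap can be closed by adding functions to the class. We sharpen his inequality by inserting a third invariant, the nerve dimension, which is monotone under inclusion. We then show that the gap cannot be closed. For every $h\ge2$ we construct an intersection-closed class of VC dimension $2$ such that every class containing it has homological dimension at least $h$. In particular, classes of VC dimension $2$ cannot be embedded in extremal or maximum classes of any bounded VC dimension. This answers a question of Chase, Chornomaz, Hanneke, Moran and Yehudayoff, who proved that an exponential increase can be necessary. It also refutes a published embedding theorem for intersection-closed classes. Finally, the same classes have spherical dimension at least $h-1$, which disproves the conjecture of Chornomaz, Moran and Waknine that spherical dimension is bounded by a function of VC dimension. In all of these results the value $2$ is the smallest possible.
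\end{abstract}

\section{Introduction}

\subsection{Intuition}

Yang \cite{yang} attaches to a class $\C$ of boolean functions a simplicial complex $\Ss_\C$, whose faces are the partial functions that extend to members of $\C$. The \textbf{homological dimension} $\hdim\C$ is one more than the highest dimension of a hole in $\Ss_\C$ or in one of its links. His main theorem on dimensions is
\begin{equation}\label{eq:yang}
\vcdim\C\le\hdim\C ,
\end{equation}
with equality for many familiar classes and for all Cohen--Macaulay classes.

The two sides can be far apart. The $n$ delta functions on $n$ points have VC dimension $1$ and homological dimension $n-1$. But this hole is an accident: add the zero function, and the homological dimension drops to $1$. Yang therefore asked whether a suitable \emph{completion} of a class always removes such behavior \cite[Section 5]{yang}.

\aside{Can every unwanted hole be filled by adding functions?}

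One kind of hole cannot. If $\C$ shatters $d$ points, then $\Ss_\C$ contains the boundary of a $d$-dimensional orthoplex. Each missing face of this sphere assigns two values to one input, so no new function will ever supply it.

We look for other holes with the same protection. Take any list of partial functions, and record which sublists are free of contradictions. The resulting complex does not depend on a class at all. If $\C$ already realizes every contradiction-free sublist, then so does every larger class, and all of them inherit the holes of this complex. The question is whether such holes can have large dimension when no large set is shattered.

\subsection{A Sixteen-Point Example}

Take the $4\times4$ grid drawn on a torus. Let $\C$ consist of the indicator functions of the empty set and of the vertex sets of all vertices, edges and unit squares. Among any three corners of a square, two are opposite, and a member of $\C$ that contains those two contains the third. So $\vcdim\C=2$.

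For each vertex $v$, let $\pf_v$ send $v$ to $1$ and send to $0$ every vertex that shares no square with $v$. A set of $\pf_v$'s is free of contradictions exactly when the $v$'s lie in one square, and then that square extends all of them. The complex of such sets has one tetrahedron per square and is homotopy equivalent to the torus. It has a two-dimensional hole, and we will see that this forces $\hdim\D\ge3$ for every $\D\supseteq\C$.

\aside{That gains one dimension. Why should it go on?}

The torus is a $4$-cycle times a $4$-cycle, and taking further products would raise the VC dimension. But the torus can also be read as a union of faces of the cube $\{0,1\}^4$, namely the faces whose free coordinates form an edge of a $4$-cycle. This second recipe can be repeated. Each repetition raises the dimension of the hole by one and leaves the VC dimension at $2$.

\subsection{Dimension Theory}

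The \textbf{nerve dimension} $\ndim\C$ is one more than the highest dimension of a protected hole of the kind just described (Definition \ref{def:ndim}). It refines \eqref{eq:yang}.

\begin{thm}\label{thm:A}
For all nonempty classes $\C\subseteq\D$ on a finite domain,
\[
\vcdim\C\ \le\ \ndim\C\ \le\ \ndim\D\ \le\ \hdim\D .
\]
\end{thm}

Our main result is that the new bound exceeds the old one by an arbitrary amount.

\begin{thm}\label{thm:B}
For every $h\ge2$ there is an intersection-closed class $\C_h$ on a finite domain such that, over every field,
\[
\vcdim\C_h=2\qquad\text{and}\qquad \ndim\C_h=\hdim\C_h=h .
\]
Hence every class $\D\supseteq\C_h$ has $\hdim\D\ge h$. Moreover, every minimal nonrealizable sample of $\C_h$ has at most three points.
\end{thm}

The last sentence concerns Yang's other lower bound, that $\hdim\C\ge|\pf|-1$ for each minimal nonrealizable sample $\pf$. So both of his bounds give at most $2$ on $\C_h$, while Theorem \ref{thm:A} gives the exact value.

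Completions have also been studied for the sake of sample compression. Floyd and Warmuth \cite{fw} proposed to embed every class of VC dimension $d$ in a maximum class of VC dimension $O(d)$, and later work allowed the more general \emph{extremal} classes. The strongest obstruction we know of is due to Chase et al.\ \cite[Theorem A]{chase}: VC dimension $2^d-1$ can be necessary. Their first open question asks whether any function of $d$ suffices. None does.

\begin{cor}\label{cor:C}
The least VC dimension of an extremal class containing $\C_h$ is exactly $h$. The same is true of Cohen--Macaulay classes. Every maximum class containing $\C_h$ has VC dimension at least $h$.
\end{cor}

This contradicts a theorem of Rubinstein and Rubinstein \cite{rr}, according to which an intersection-closed class of VC dimension $d$ lies in an extremal class of VC dimension at most $11d$. Section \ref{sec:rr} locates the error in their proof.

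\subsection{Antipodal Spheres}

The holes in Theorem \ref{thm:B} are built like tori, and one might hope that VC dimension at least controls \emph{spheres}. Chornomaz, Moran and Waknine \cite{cmw} define the \textbf{spherical dimension} $\sd\C$ as the largest $m$ for which there is a continuous odd map $S^m\to\Ss_\C$. Here the antipodal map on the target flips all labels. They conjectured that $\sd$ is bounded by a function of $\vcdim$ \cite[Conjecture 1]{cmw}. This fails too.

\begin{thm}\label{thm:D}
$\sd\C_h\ge h-1$ for every $h\ge2$.
\end{thm}

VC dimension $2$ is optimal throughout. A class of VC dimension at most $1$ lies in an extremal class of VC dimension at most $1$, and has spherical dimension at most $1$; see \cite{cmw}. What we do not optimize is the size of the domain, which for $\C_h$ is a tower of exponentials of height $h$.

\bigskip

Section \ref{sec:theory} proves Theorem \ref{thm:A} and develops the construction. Section \ref{sec:app} deduces the remaining results, with consequences for list replicability and for halfspaces with margin. Section \ref{sec:disc} discusses earlier work, including the sources of the construction, and Section \ref{sec:future} lists open problems. The proof of one topological lemma is deferred to the appendix.

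\section{Theory}\label{sec:theory}

\subsection{Background and Notation}

Fix a field $\kk$; all homology has coefficients in $\kk$. A \textbf{class} is a nonempty set of functions $V\to\{0,1\}$, with $V$ finite. We identify a function with the subset of $V$ it indicates. Two partial functions are \textbf{compatible} if they agree wherever both are defined. A \textbf{minimal nonrealizable sample} of $\C$ is a partial function with no extension in $\C$, all of whose proper restrictions have one.

For a partial function $\pf$, let $\Gamma\pf$ be the complement of its graph in $V\times\{0,1\}$. Thus $\Gamma g\subseteq\Gamma\pf$ iff $g$ extends $\pf$. The \textbf{canonical ideal} of $\C$ is
\[
I^\star_\C=\langle \mathbf x^{\Gamma g}:g\in\C\rangle\ \subseteq\ \kk[x_{v,b}:v\in V,\ b\in\{0,1\}],
\]
and $\hdim\C$ is the length of its minimal free resolution \cite{yang}.

We realize $\Ss_\C$ inside the unit sphere of the $1$-norm on $\mathbb R^V$. Say that $g$ \textbf{realizes} $w\in\mathbb R^V$ if $g(v)=1$ whenever $w_v>0$ and $g(v)=0$ whenever $w_v<0$. Then $\Ss_\C$ is the set of unit vectors realized by members of $\C$.

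For a simplicial complex $K$, we view $|K|$ as the space of probability vectors whose support is a face. The complex is \textbf{flag} if all of its minimal nonfaces have two elements. We write $\Sigma X$ for the unreduced suspension of a space $X$, a quotient of $[-1,1]\times X$.

Every class $\E$ shatters at least $|\E|$ sets \cite{pajor}, and $\E$ is \textbf{extremal} if equality holds. Maximum classes are extremal. We use two known results about $\hdim$.

\begin{prop}[{\cite[Section 4]{ceyz}}]\label{prop:rank}
If $\C$ is intersection-closed, then $\hdim\C$ is at most the \textbf{rank} of $\C$, the largest $r$ for which $\C$ contains a chain $F_0\subsetneq\dots\subsetneq F_r$.
\end{prop}

\begin{prop}\label{prop:extremal}
Extremal classes are Cohen--Macaulay, and every Cohen--Macaulay class $\E$ satisfies $\hdim\E=\vcdim\E$.
\end{prop}

\begin{proof}
The second statement is in \cite[Section 3.2]{yang}. It is also shown there that $\E$ is Cohen--Macaulay if it is the vertex set of a subcomplex of $[0,1]^V$ that meets each face of the cube in an empty or acyclic complex. For extremal $\E$, take the union of all cubes with vertices in $\E$. This complex is contractible, and the nonempty intersections of $\E$ with faces of the cube are again extremal \cite{ccmw}.
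\end{proof}

\subsection{The Nerve Dimension}

\begin{defn}\label{def:ndim}
Let $\Phi=(\pf_j)_{j\in J}$ be a finite family of partial functions. Its \textbf{nerve} $N(\Phi)$ is the complex of all $\sigma\subseteq J$ such that the $\pf_j$ with $j\in\sigma$ are pairwise compatible. The family is \textbf{coherent} for $\C$ if, for every $\sigma\in N(\Phi)$, these $\pf_j$ have a common extension in $\C$. The \textbf{nerve dimension} of $\C$ is
\[
\ndim\C=\sup\{\,i:\ \rH_{i-1}(N(\Phi))\ne0\text{ for some $\Phi$ coherent for }\C\,\}.
\]
\end{defn}

The empty family has nerve $\{\emptyset\}$, so $\ndim\C\ge0$.

The proof below is the classical argument that nerves of convex sets in $\mathbb R^h$ have no homology in dimensions $h$ and above (see \cite{wegner}). A free resolution plays the role of $\mathbb R^h$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\C$ shatters $U$, then the $2|U|$ one-point functions on $U$ form a coherent family. Its nerve is the boundary of an orthoplex, a sphere of dimension $|U|-1$. This gives the first inequality. The second holds because a family coherent for $\C$ is coherent for $\D$.

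For the third, let $h=\hdim\D$ and let $\Phi$ be coherent for $\D$. If $h=0$, then $I^\star_\D$ is principal and $\D$ is a single function. That function extends every $\pf_j$, so $N(\Phi)$ is a simplex or $\{\emptyset\}$, and we are done. Assume $h\ge1$.

Let $F_\bullet$ be the minimal multigraded free resolution of $I^\star_\D$, and fix a homogeneous basis. All basis elements have squarefree degrees. For $b\subseteq V\times\{0,1\}$, let $A(b)$ be the degree $b$ part of $F_\bullet$, a complex of vector spaces, and put $A=A(V\times\{0,1\})$. Multiplication by a monomial identifies $A(b)$ with the subcomplex of $A$ spanned by the basis elements whose degree is contained in $b$. In particular, $A(b)\cap A(b')=A(b\cap b')$. The homology of $A(b)$ is $(I^\star_\D)_b$, placed in degree $0$.

Set $A_j=A(\Gamma\pf_j)$, and set $A_\sigma=\bigcap_{j\in\sigma}A_j$ for nonempty $\sigma\subseteq J$. The homology of $A_\sigma$ is $\kk$ in degree $0$ if the $\pf_j$ with $j\in\sigma$ have a common extension in $\D$, and it vanishes otherwise. By coherence, the first case occurs iff $\sigma\in N(\Phi)$. Inclusions induce the identity between these copies of $\kk$.

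Let $B=\sum_jA_j$, and consider the Mayer--Vietoris double complex
\[
E_{p,q}=\bigoplus_{|\sigma|=p+1}(A_\sigma)_q .
\]
For fixed $q$, it splits into one summand for each basis element $e$ of $B_q$, and that summand is the chain complex of the full simplex on $\{j:e\in A_j\}$. So the total complex has the homology of $B$. Taking homology in the $q$ direction first leaves the simplicial chain complex of $N(\Phi)$. Therefore $H_i(N(\Phi))\cong H_i(B)$ for all $i$.

If $i\ge h$, then $A$ is exact in degree $i$ and $A_{i+1}=0$. So $A$ has no nonzero $i$-cycles, and neither does its subcomplex $B$. Thus $H_i(N(\Phi))=0$ for all $i\ge h$, which gives $\ndim\D\le h$.
\end{proof}

\subsection{Narrow Closure Systems}

\begin{defn}
A \textbf{closure system} on a finite set $V$, with $|V|\ge2$, is an intersection-closed family $L$ of subsets of $V$ that contains $\emptyset$, $V$ and all singletons. We write $\cl A$ for the smallest member of $L$ containing $A$. The system is \textbf{narrow} if among any three points of $V$, one lies in the closure of the other two. We associate to $L$ a class and a complex:
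\[
\C(L)=L\setminus\{V\},\qquad K(L)=\{A\subseteq V:\cl A\ne V\}.
\]
\end{defn}

In the language of lattices, narrow means breadth at most two.

\begin{lemma}\label{lem:narrow}
Let $L$ be narrow.
\begin{enumerate}
\item Among any three subsets of $V$, one lies in the closure of the union of the other two.
\item Every $A\subseteq V$ has a subset of size at most $2$ with the same closure. Hence $K(L)$ is flag.
\item $\vcdim\C(L)\le2$, and minimal nonrealizable samples of $\C(L)$ have at most three points.
\item If $\rH_{i-1}(K(L))\neq0$, then $\ndim\C(L)\ge i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, choose in each set a point outside the closure of the union of the other two. These three points violate narrowness.

(2) From any three distinct points of $A$, one can be deleted without changing the closure. So every nonface of $K(L)$ contains a nonface of size at most $2$, and all singletons are faces.

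(3) If $c\in\cl\{a,b\}$, then no member of $L$ contains $a$ and $b$ but omits $c$. So no triple is shattered. A partial function with $1$-set $A$ and $0$-set $B$ has an extension in $\C(L)$ iff $\cl A\ne V$ and $B\cap\cl A=\emptyset$. By (2), a failure of this condition is witnessed by at most two points of $A$ and one point of $B$.

(4) Write $K=K(L)$. For $v\in V$, let $\pf_v$ send $v$ to $1$ and send every $u$ with $\{u,v\}\notin K$ to $0$. Then $\pf_u$ and $\pf_v$ are compatible iff $\{u,v\}\in K$. Since $K$ is flag, it is the nerve of $(\pf_v)_{v\in V}$. Now let $v\in\sigma\in K$. The set $\cl\sigma$ is a face of $K$ containing $v$, so it contains no $u$ with $\{u,v\}\notin K$. Thus $\cl\sigma\in\C(L)$ extends $\pf_v$, and the family is coherent.
\end{proof}

\subsection{Powers}

\begin{defn}
Let $L$ be a closure system on $V$, and let $V'=\{0,1,2\}^V$ be the set of words indexed by $V$. For $a\in V'$ and $F\in L$, put
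\[
Q(a,F)=\{w\in V': w_i=a_i\text{ for all }i\notin F\}.
\]
The \textbf{power} of $L$ is the family $L'$ consisting of $\emptyset$ and all the sets $Q(a,F)$.
\end{defn}

Two letters would suffice for Theorem \ref{thm:B}. The third is used for Theorem \ref{thm:D}.

For $A\subseteq V'$, let $\var A\subseteq V$ be the set of coordinates on which the words of $A$ do not all agree.

\begin{prop}\label{prop:power}
$L'$ is a closure system on $V'$, and $A\in K(L')$ iff $\var A\in K(L)$. The rank of $\C(L')$ is at most one more than that of $\C(L)$. If $L$ is narrow, then so is $L'$.
\end{prop}

\begin{proof}
If $Q(a,F)$ and $Q(b,G)$ share a word $c$, their intersection is $Q(c,F\cap G)$. Also $Q(a,\emptyset)=\{a\}$, and $Q(a,F)=V'$ iff $F=V$. So $L'$ is a closure system, and
\[
\cl A=Q(a,\cl\var A)\qquad\text{for every }a\in A .
\]
This gives the description of $K(L')$. A chain of nonempty members of $\C(L')$ has the form $Q(a,F_0)\subsetneq\dots\subsetneq Q(a,F_r)$, where $F_0\subsetneq\dots\subsetneq F_r$ is a chain in $\C(L)$. This gives the bound on the rank.

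Now let $L$ be narrow and let $a,b,c\in V'$. Let $T_a=\{i:a_i\ne b_i=c_i\}$ be the set of coordinates where $a$ is the odd one out, and define $T_b$ and $T_c$ likewise. By Lemma \ref{lem:narrow}(1), we may rename the words so that $T_c\subseteq\cl(T_a\cup T_b)$. Directly from the definitions,
\[
T_a\cup T_b\subseteq\var\{a,b\}\qquad\text{and}\qquad\var\{a,c\}\subseteq\var\{a,b\}\cup T_c .
\]
Hence $\var\{a,c\}\subseteq\cl\var\{a,b\}$, which says that $c\in\cl\{a,b\}$.
\end{proof}

So powers do not raise the VC dimension above $2$. Next we show that they raise the dimension of holes. Write $K=K(L)$ and $K'=K(L')$, and let
\[
Z=\{p\in[0,1]^V:\ \{i:0<p_i<1\}\in K\}.
\]
This union of faces of the cube is the \emph{real moment-angle complex} of $K$. For $j\in\{1,2\}$ and $p\in Z$, let $\alpha_j(p)$ be the distribution of a random word with independent letters, whose $i$th letter is $j$ with probability $p_i$ and $0$ otherwise. Then $\var\supp\alpha_j(p)=\{i:0<p_i<1\}$, so $\alpha_j$ is a continuous map $Z\to|K'|$.

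\begin{prop}\label{prop:hole}
If $d\ge0$ and $\rH_d(K)\ne0$, then $\rH_{d+1}(K')\ne0$.
\end{prop}

\begin{proof}
For $\nu\in|K'|$, put $\beta(\nu)_i=\nu\{w:w_i\ne0\}$. If $0<\beta(\nu)_i<1$, then $i\in\var\supp\nu$. So $\beta$ maps $|K'|$ into $Z$. Since $\beta\alpha_1$ is the identity, it suffices to show that $H_{d+1}(Z)\neq0$. This is part of the standard decomposition of the homology of $Z$ \cite{bbcg}, and we recall the reason.

The cellular chain complex of $[0,1]$ has the basis $[0]$, $\epsilon=[1]-[0]$ and $e$, where $e$ is the edge and $\partial e=\epsilon$. The chain complex of $Z$ has as a basis the tensor products of these elements, one factor for each $i\in V$, in which the positions of the factors $e$ form a face of $K$. The differential does not change the positions of the factors $[0]$. So the products with no factor $[0]$ span a direct summand. This summand has one basis element in degree $|\sigma|$ for each $\sigma\in K$, and it is the augmented chain complex of $K$ shifted up by one. Hence $\rH_d(K)$ is a summand of $H_{d+1}(Z)$.
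\end{proof}

\subsection{Conflicting Pairs}

To find spheres we need a space with an involution. For a narrow system $L$, define the space of \textbf{conflicting pairs}
\[
X(L)=\{(\lambda,\mu)\in|K|\times|K|:\ \supp\lambda\cup\supp\mu\notin K\},
\]
with the involution that swaps $\lambda$ and $\mu$. Since $K$ is flag, $(\lambda,\mu)$ lies in $X(L)$ iff there are $u\in\supp\lambda$ and $v\in\supp\mu$ with $\{u,v\}\notin K$.

The formula
\[
\iota(\lambda,\mu)=\bigl(\alpha_1(\lambda/2),\ \alpha_1(\mu/2)\bigr)
\]
defines an equivariant map $\iota:X(L)\to X(L')$. Indeed, the words in the two supports on the right, taken together, vary on exactly the coordinates in $\supp\lambda\cup\supp\mu$.

We will show that $\iota$ becomes null-homotopic after a single suspension. The tool is the following lemma, which is inclusion--exclusion carried out with loops.

\begin{lemma}\label{lem:susp}
Let $f:X\to Y$ be continuous, and let $r_1,\dots,r_m$ be commuting continuous self-maps of $Y$ with a common fixed point $y_0$. Suppose that
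\begin{enumerate}
\item each $r_jf$ is homotopic to the constant map with value $y_0$;
\item there are continuous functions $\tau_1,\dots,\tau_m:X\to[0,1]$, with no point at which all of them are positive, such that $\tau_j(x)<1$ implies $r_jf(x)=f(x)$.
\end{enumerate}
Then $\Sigma f:\Sigma X\to\Sigma Y$ is null-homotopic.
\end{lemma}

\begin{proof}
See Appendix \ref{sec:omitted}.
\end{proof}

\begin{prop}\label{prop:null}
If $L$ is narrow, then $\Sigma\iota:\Sigma X(L)\to\Sigma X(L')$ is null-homotopic.
\end{prop}

\begin{proof}
We factor $\iota$, up to a homotopy that need not be equivariant, through the space
\[
Y=\{(p,q)\in Z\times Z:\ \supp p\cup\supp q\notin K\}.
\]

\emph{The map out of $Y$.} Put $g(p,q)=(\alpha_1(p),\alpha_2(q))$. If $p_i>0$, then the letter $1$ occurs at coordinate $i$ in the support of $\alpha_1(p)$, and it never occurs in the support of $\alpha_2(q)$. The same holds for the letter $2$ when $q_i>0$, with the roles exchanged. So the union of the two supports varies on all of $\supp p\cup\supp q$, and $g$ maps $Y$ into $X(L')$.

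\emph{The map into $Y$.} Let $R$ be the set of ordered pairs $(u,v)$ with $\{u,v\}\notin K$. The function
\[
\theta(\lambda,\mu)=\max_{(u,v)\in R}\min(\lambda_u,\mu_v)
\]
is continuous and positive on $X(L)$. Define $f(\lambda,\mu)=(p,q)$ by
\[
p_i=\min(1,2\lambda_i/\theta),\qquad q_i=\min(1,2\mu_i/\theta).
\]
Since $\supp p=\supp\lambda$ and $\supp q=\supp\mu$, we have $(p,q)\in Y$.

\emph{The homotopy $\iota\simeq gf$.} Keep the first component of $\iota$ fixed. In the second, at time $t\in[0,1]$, let the $i$th letter be $0$, $1$, $2$ with probabilities $1-\mu_i/2$, $(1-t)\mu_i/2$, $t\mu_i/2$. Throughout, the second support varies on exactly $\supp\mu$, and the union of the two supports varies on exactly $\supp\lambda\cup\supp\mu$. So this is a homotopy in $X(L')$ from $\iota(\lambda,\mu)$ to $g(\lambda/2,\mu/2)$. Next, move $(\lambda/2,\mu/2)$ to $f(\lambda,\mu)$ along a straight line. The supports do not change, so the line stays in $Y$.

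It remains to apply Lemma \ref{lem:susp} to $f$. For $(u,v)\in R$, let $r_{uv}:Y\to Y$ reset the two coordinates $p_u$ and $q_v$ to $1$. This can only enlarge supports and shrink sets of fractional coordinates, so it does map $Y$ to $Y$. These maps commute, and they fix $y_0=(\mathbf 1,\mathbf 1)$, which lies in $Y$ because $V\notin K$.

To contract $r_{uv}f$, scale all coordinates other than $p_u$ and $q_v$ down to $0$. The fractional coordinates of $p$ and $q$ stay inside $\supp\lambda$ and $\supp\mu$, and the union of the supports always contains the nonface $\{u,v\}$. So we stay in $Y$ and end at a constant map. Raising the zero coordinates to $1$, one at a time, moves this constant to $y_0$ within $Y$. This is condition (1).

For condition (2), put
\[
\tau_{uv}=\min\bigl(1,\ 2-2\min(\lambda_u,\mu_v)/\theta\bigr).
\]
This vanishes for a pair $(u,v)$ attaining the maximum $\theta$. If $\tau_{uv}<1$, then $\lambda_u,\mu_v>\theta/2$, so $p_u=q_v=1$ and $r_{uv}$ fixes $f(\lambda,\mu)$.

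Thus $\Sigma f$ is null-homotopic, and so is $\Sigma\iota\simeq\Sigma g\circ\Sigma f$.
\end{proof}

\section{Applications}\label{sec:app}

Let $L_1$ be the family of all subsets of a two-point set $V_1$, and let $L_{h+1}=L_h'$. We define
\[
\C_h=\C(L_h).
\]
The domain $V_h$ of $\C_h$ satisfies $|V_1|=2$ and $|V_{h+1}|=3^{|V_h|}$. The system $L_1$ is narrow, because two of any three points of $V_1$ coincide. By Proposition \ref{prop:power}, every $L_h$ is narrow and $\C_h$ has rank at most $h$.

\subsection{Dimension Theory}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The class $\C_h$ is intersection-closed. Lemma \ref{lem:narrow}(3) gives $\vcdim\C_h\le2$ and the statement about nonrealizable samples. For $h\ge2$, the class contains $\emptyset$, all singletons, and the three-element sets $Q(a,\{i\})$. So it shatters a pair.

The complex $K(L_1)$ consists of two points, so $\rH_0(K(L_1))\ne0$. By Proposition \ref{prop:hole} and induction, $\rH_{h-1}(K(L_h))\ne0$. Lemma \ref{lem:narrow}(4) now gives $\ndim\C_h\ge h$, and Proposition \ref{prop:rank} gives $\hdim\C_h\le h$. Theorem \ref{thm:A} does the rest.
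\end{proof}

\subsection{Cohen--Macaulay and Extremal Completions}

The lower bounds in Corollary \ref{cor:C} are now immediate. For the matching upper bound we show that an intersection-closed class does have an extremal completion controlled by its rank. The construction imitates the no-broken-circuit sets of matroid theory.

\begin{prop}\label{prop:completion}
An intersection-closed class $\PP$ of rank $r$ is contained in an extremal class of VC dimension at most $r$.
\end{prop}

\begin{proof}
Let $K$ be the family of all subsets of members of $\PP$. For $A\in K$, let $\cl A$ be the smallest member of $\PP$ containing $A$. Order the domain $V$ linearly, write $A_{>x}=\{y\in A:y>x\}$, and define
\begin{align*}
\E&=\{A\in K:\ x\notin\cl A_{>x}\text{ for all }x\in V\setminus A\},\\
\mathcal B&=\{B\in K:\ x\notin\cl B_{>x}\text{ for all }x\in B\}.
\end{align*}
Clearly $\PP\subseteq\E$.

For $B\in\mathcal B$, put $\widehat B=B\cup\{x:x\in\cl B_{>x}\}$. Then $\widehat B\subseteq\cl B$, and $\cl\widehat B_{>x}=\cl B_{>x}$ for all $x$. It follows that $\widehat B\in\E$ and that $B=\{x\in\widehat B:x\notin\cl\widehat B_{>x}\}$. So $B\mapsto\widehat B$ is injective, and $|\mathcal B|\le|\E|$.

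Suppose $\E$ shatters $U$. Then $U\in K$. For $x\in U$, choose $A\in\E$ with $A\cap U=U\setminus\{x\}$. Then $x\notin\cl A_{>x}\supseteq\cl U_{>x}$. Thus $U\in\mathcal B$. So $\E$ shatters at most $|\E|$ sets, and it is extremal.

Finally, if $B=\{x_1>\dots>x_s\}\in\mathcal B$, then the sets $\cl\{x_1,\dots,x_t\}$ for $0\le t\le s$ form a strict chain in $\PP$. Hence $s\le r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
If $\E\supseteq\C_h$ is maximum, extremal or Cohen--Macaulay, then $\vcdim\E=\hdim\E\ge h$ by Proposition \ref{prop:extremal} and Theorem \ref{thm:B}. Proposition \ref{prop:completion} supplies an extremal, hence Cohen--Macaulay, class attaining the bound.
\end{proof}

\subsection{Antipodal Spheres}

Give $\Sigma X(L)$ the involution $(t,\lambda,\mu)\mapsto(-t,\mu,\lambda)$.

\begin{lemma}\label{lem:sphere}
For every $h\ge1$ there is a continuous equivariant map $S^h\to\Sigma X(L_h)$.
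\end{lemma}

\begin{proof}
The space $X(L_1)$ consists of two points, which the involution swaps. So $\Sigma X(L_1)$ is $S^1$ with the antipodal map.

Given an equivariant map $\varphi:S^h\to\Sigma X(L_h)$, the composite $\Sigma\iota\circ\varphi:S^h\to\Sigma X(L_{h+1})$ is equivariant. It is also null-homotopic, by Proposition \ref{prop:null}. So it extends from the equator of $S^{h+1}$ to the upper hemisphere, and equivariance extends it to the lower hemisphere.
\end{proof}

The whole induction uses only one suspension coordinate. Realizing a suspension by an extra free input would raise the VC dimension to $3$. The next lemma avoids that cost.

\begin{lemma}\label{lem:realize}
If $L$ is narrow, there is a continuous equivariant map $\Sigma X(L)\to\Ss_{\C(L')}\cap(-\Ss_{\C(L')})$.
\end{lemma}

\begin{proof}
Let $o\in V'$ be the zero word. Identify each $u\in V$ with the word that has $1$ at coordinate $u$ and $0$ elsewhere, so that $\mathbb R^V\subseteq\mathbb R^{V'}$. For $F\in\C(L)$, the set $Q(o,F)$ belongs to $\C(L')$. It contains $o$, and it contains $u\in V$ iff $u\in F$.

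For $(\lambda,\mu)\in X(L)$, define nonzero nonnegative vectors $a,b\in\mathbb R^V$ by
\[
a_u=\lambda_u\sum_{v:\{u,v\}\notin K}\mu_v,\qquad b_u=\mu_u\sum_{v:\{u,v\}\notin K}\lambda_v .
\]
Put $F=\cl\supp\lambda$ and $G=\cl\supp\mu$, both in $\C(L)$. Then $\supp a\subseteq F$. Each point of $\supp b$ forms a nonface with a point of the face $F$, so $\supp b\cap F=\emptyset$. Symmetrically, $\supp b\subseteq G$ and $\supp a\cap G=\emptyset$.

With $\delta_o$ the unit vector at $o$, define
\[
w(t,\lambda,\mu)=\begin{cases}
a-(1-2t)\,b,&0\le t\le\frac12,\\[2pt]
(2-2t)\,a+(2t-1)\,\delta_o,&\frac12\le t\le1,
\end{cases}
\]
and put $w(-t,\mu,\lambda)=-w(t,\lambda,\mu)$. The definitions agree at $t=0$, because swapping $\lambda$ and $\mu$ swaps $a$ and $b$. At $t=\pm1$ the value is $\pm\delta_o$. So $w$ is a continuous, equivariant, nowhere zero map on $\Sigma X(L)$.

For $0\le t\le1$, the vector $w$ is realized by $Q(o,F)$. The vector $-w$ is realized by $Q(o,G)$ when $t\le\frac12$, and by $\emptyset$ when $t\ge\frac12$. So $w/\|w\|_1$ is the required map.
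\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Compose the maps $S^{h-1}\to\Sigma X(L_{h-1})\to\Ss_{\C_h}$ from Lemmas \ref{lem:sphere} and \ref{lem:realize}.
\end{proof}

A class of VC dimension $2$ has dual VC dimension at most $7$ \cite{assouad}. So Theorem \ref{thm:D} also disproves Conjectures 2 and 3 of \cite{cmw}, which bound $\sd$ in terms of the VC dimension and the dual VC dimension together.

The \emph{list replicability number} $\mathrm{LR}(\C)$ is the least $\ell$ such that $\C$ can be PAC learned, to any accuracy and confidence, by an algorithm whose output lies with that confidence in a list of $\ell$ hypotheses depending only on the distribution. Blondal et al.\ \cite[Theorem 1.1]{blondal} bound the $\mathbb Z_2$-index of a class on a finite domain by $2\,\mathrm{LR}(\C)-1$. By the Borsuk--Ulam theorem, the same bound holds for $\sd\C$.

\begin{cor}\label{cor:lr}
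$\mathrm{LR}(\C_h)\ge h/2$. In particular, the list replicability number of a finite class is not bounded by any function of its VC dimension.
\end{cor}

Chornomaz, Moran and Waknine also showed how to turn spheres into disambiguations of halfspaces with margin. Their reduction gives the following.

\begin{cor}\label{cor:margin}
For every $m\ge1$ there are $\varepsilon>0$ and functions $g_p:S^m\to\{0,1\}$, for $p\in S^m$, such that $g_p(x)=1$ and $g_p(-x)=0$ whenever $\|x-p\|\le\varepsilon$, and the class $\{g_p\}$ has VC dimension at most $2$.
\end{cor}

\begin{proof}
Let $\varphi:S^m\to\Ss_{\C_{m+1}}$ be continuous and odd, and let $n=|V_{m+1}|$. Choose $c_p\in\C_{m+1}$ realizing $\varphi(p)$. Order the domain, and let $v(x)$ be the first coordinate at which $|\varphi(x)_v|$ is largest. This largest value is at least $1/n$, and $v(-x)=v(x)$.

Put $g_p(x)=c_p(v(x))$ if $\varphi(x)_{v(x)}>0$, and $g_p(x)=1-c_p(v(x))$ otherwise. Then $g_p(-x)=1-g_p(x)$. The class $\{g_p\}$ arises from a subclass of $\C_{m+1}$ by deleting, repeating and negating coordinates, so its VC dimension is at most $2$.

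Choose $\varepsilon$ so that $\|x-p\|\le\varepsilon$ implies $\|\varphi(x)-\varphi(p)\|_\infty<1/n$. For such $x$, the vectors $\varphi(x)$ and $\varphi(p)$ have the same nonzero sign at $v(x)$. Hence $g_p(x)=1$.
\end{proof}

Here $\varepsilon$ must depend on $m$. For a fixed margin, Bourneuf, Kiladjian and Thomass\'e \cite{bkt} proved that the VC dimension of every disambiguation tends to infinity with $m$.

\section{Discussion}\label{sec:disc}

\subsection{Embeddings of Intersection-Closed Classes}\label{sec:rr}

Theorem 4.4 of \cite{rr}, together with Theorem 4.1 there, would place every $\C_h$ in an extremal class of VC dimension at most $22$. By Corollary \ref{cor:C}, this is false for $h\ge23$. The error can be seen on four points.

The construction in \cite{rr} orders the domain. For each pair $w\subsetneq v$ in the class, it adds the sets obtained from $v$ by deleting the elements of $v\setminus w$ one at a time, in order. A lemma then asserts that the enlarged class is intersection-closed. Its proof treats the deleted elements as an initial segment of $v$, whereas they are only an initial segment of $v\setminus w$.

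For example, start from $\{\emptyset,\{1,2\},\{1,2,3,4\}\}$. The construction adds
\[
\{2,3,4\},\quad\{3,4\},\quad\{4\},\quad\{1,2,4\},\quad\{2\}.
\]
The intersection $\{2,3,4\}\cap\{1,2,4\}=\{2,4\}$ is missing. The result is an $8$-cycle in the $4$-cube, which is not extremal.

The bound on list replicability by the minimum star number in \cite{blondal} is deduced from this embedding theorem. It would give $\mathrm{LR}(\C_h)\le23$, so by Corollary \ref{cor:lr} it fails as well. The index bound that we quoted from \cite{blondal} does not depend on the embedding theorem.

None of this is evidence against the sample compression conjecture itself. By Lemma \ref{lem:narrow}(2), a sample realizable by $\C_h$ can be compressed to at most two of its positive points.

\subsection{Polytopes, Coxeter Groups and Polyhedral Products}

The power of a closure system is a version of Danzer's power construction for incidence complexes \cite{danzer}. The passage from $K$ to $K'$ is close to the thickening that Osajda \cite{osajda} iterated to build flag complexes with high-dimensional homology and no induced $4$-cycles. Such complexes were first found by Januszkiewicz and \'Swi\k{a}tkowski \cite{js}. Constantinescu, Kahle and Varbaro \cite{ckv} used Osajda's method to produce ideals with linear syzygies and large regularity. Holmsen \cite{holmsen} uses such complexes to separate the Radon number of a convexity space from the homology of its nerves.

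The absence of induced $4$-cycles does not bound the VC dimension of the facets. The additional observations here are that powers preserve narrowness (Proposition \ref{prop:power}), and that the homology of the resulting flag complex survives in every larger class.

Lemma \ref{lem:susp} uses the idea behind the splitting of a suspended polyhedral product \cite{bbcg}; see also the fat wedge filtration of Iriye and Kishimoto \cite{ik}. Proposition \ref{prop:null} adapts that idea to pairs of points in conflict.

\section{Future Work}\label{sec:future}

\paragraph{How fast can the gap grow?}
Our examples give nerve dimension and spherical dimension of order $\log^*n$ for classes of VC dimension $2$ on $n$ points. We have no matching upper bound, and much smaller examples may exist.

\paragraph{Is the nerve dimension the only obstruction?}
For $\C_h$, and for every class with $\vcdim=\hdim$, the nerve dimension equals the least homological dimension of a larger class. Is this least value always bounded by a function of $\ndim$?

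\paragraph{Does small homological dimension give an extremal completion?}
Corollary \ref{cor:C} rules out a bound in terms of VC dimension. It leaves open whether every class $\C$ lies in an extremal class of VC dimension $O(\hdim\C)$.

\appendix
\section{Omitted Proofs}\label{sec:omitted}

\begin{proof}[Proof of Lemma \ref{lem:susp}]
Let $s$ be the south pole of $\Sigma Y$. For $y\in Y$, let $\gamma_y$ be the meridian through $y$, running from $s$ to the north pole. A \emph{loop family} is a continuous map $\ell:X\times[0,1]\to\Sigma Y$ such that each $\ell_x=\ell(x,\cdot)$ is a loop at $s$. Homotopy classes of loop families form a group under concatenation. Composition with $\Sigma r_j$ is an endomorphism $\rho_j$ of this group.

Let $\ell^0_x$ be $\gamma_{f(x)}$ followed by the reverse of $\gamma_{y_0}$. Condition (1) and $r_jy_0=y_0$ give $\rho_j[\ell^0]=1$ for every $j$. We will show that $[\ell^0]=1$.

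For $j=1,\dots,m$, define
\[
\ell^j_x(t)=\begin{cases}
\ell^{j-1}_x\bigl(2t\,\tau_j(x)\bigr),&0\le t\le\frac12,\\[2pt]
\Sigma r_j\Bigl(\ell^{j-1}_x\bigl((2-2t)\,\tau_j(x)\bigr)\Bigr),&\frac12\le t\le1.
\end{cases}
\]
In words, follow $\ell^{j-1}_x$ until time $\tau_j(x)$, and return along its image under $\Sigma r_j$. We check by induction that $\ell^j$ is a loop family with the following property:
\begin{equation}\label{eq:fixed}
\text{if }r_kf(x)=f(x)\text{, then }\Sigma r_k\text{ fixes every point of }\ell^j_x .
\end{equation}
This is clear for $j=0$. Assume it for $j-1$. The two halves of $\ell^j_x$ agree at $t=\frac12$: if $\tau_j(x)=1$, both equal $s$, and if $\tau_j(x)<1$, they agree by condition (2) and \eqref{eq:fixed}. So $\ell^j$ is a loop family. It inherits \eqref{eq:fixed} because $r_k$ commutes with $r_j$.

The same argument applies with $\tau_j$ replaced by $\tau_j+z(1-\tau_j)$, for $z\in[0,1]$, since this function is less than $1$ only where $\tau_j$ is. Letting $z$ run from $0$ to $1$ shows that
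\[
[\ell^j]=[\ell^{j-1}]\cdot\bigl(\rho_j[\ell^{j-1}]\bigr)^{-1}.
\]
Since $\rho_j[\ell^0]=1$, induction gives $[\ell^j]=[\ell^0]$ for all $j$.

On the other hand, each $x$ has an index $j$ with $\tau_j(x)=0$. For that $j$ the loop $\ell^j_x$ is constant, and then so are $\ell^{j+1}_x,\dots,\ell^m_x$. Thus $\ell^m$ is the constant family, and $[\ell^0]=1$.

It follows that the family of paths $x\mapsto\gamma_{f(x)}$ is homotopic, with endpoints fixed, to the family $x\mapsto\gamma_{y_0}$. This homotopy descends to $\Sigma X$. It deforms $\Sigma f$ to a map that factors through an interval, so $\Sigma f$ is null-homotopic.
\end{proof}

\end{document}
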